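\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Sp{\mathbb{S}}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\cH{\mathcal{H}}
\def\cM{\mathcal{M}}
\def\cX{\mathcal{X}}
\def\cE{\mathcal{E}}
\def\Bbar{\overline{B}}
\def\pa{\partial}
\def\ep{\epsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator*{\Res}{Res}

\title{Generic uniqueness in fixed angle inverse scattering\\ for sound speeds and Riemannian metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

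\begin{document}
\maketitle

\begin{abstract}
We study the recovery of a sound speed, or of a Riemannian metric up to diffeomorphism, from the far field of one incident plane wave at all frequencies. In every dimension $n\geq 2$, we prove that a generic smooth medium which is Euclidean outside a ball is determined by these data among all media which are Euclidean outside that ball. The medium may be far from Euclidean and may have caustics and trapped rays. Every smooth medium acquires this uniqueness property almost surely when it is surrounded by an arbitrarily weak smooth random layer. We also prove that the backscattering map is injective, up to diffeomorphism, on a dense $G_\delta$ set of sound speeds or metrics. The proofs rest on a completeness theorem for resonant states.
\end{abstract}

\section{Introduction}

\subsection{The statement of the problem}

The fixed angle inverse scattering problem asks whether one experiment identifies an acoustic medium. One plane wave containing all frequencies is sent in, and the scattered wave is recorded far away. For a variable sound speed, uniqueness is known near the constant speed \cite{Rom,MPS}. Without smallness, Oksanen, Rakesh and Salo \cite{ORS} proved that one particular medium, the homogeneous one, can be told apart from all the others, and they raised the question of going from this rigidity statement to injectivity. We prove that a \emph{generic} medium can be told apart from all the others.

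Throughout, $n\geq2$, $B_r$ is the open ball of radius $r$ about the origin in $\R^n$, $B=B_1$, and $\Sp$ is the unit sphere. Waves are solutions of $(\pa_t^2+P)U=0$, where
\[
P=-\rho^{-1}\Delta \quad\text{(sound speed $\rho^{-1/2}$)}
\qquad\text{or}\qquad
P=-\Delta_g\quad\text{(Riemannian metric $g$)},
\]
and $\rho=1$, $g=I$ outside $B$. For $k>0$ and $\omega\in\Sp$, put $e_{k,\omega}(x)=e^{ik\omega\cdot x}$. There is a unique solution $u(k,\omega)$ of $(P-k^2)u=0$ such that $u-e_{k,\omega}$ satisfies the Sommerfeld radiation condition. The scattering amplitude $A$ is defined by
\[
(u-e_{k,\omega})(r\theta)=c_n\,k^{\frac{n-3}2}\,r^{-\frac{n-1}2}\,e^{ikr}\big(A(k,\theta,\omega)+o(1)\big),\qquad r\to\infty,
\]
with the constant $c_n\neq0$ chosen so that \eqref{eq:A} below holds. For a \textbf{single} direction $\omega$, the forward map is
\[
\cF_\omega:\ P\mapsto \big[A(k,\theta,\omega)\big]_{k>0,\ \theta\in\Sp}.
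\]
We also write $\cF_\omega(\rho)$ and $\cF_\omega(g)$. If $\Psi$ is a diffeomorphism equal to the identity outside $B$, then $\cF_\omega(\Psi^*g)=\cF_\omega(g)$.

By analyticity, $\cF_\omega(P)$ is determined by its restriction to any open set of frequencies and observation directions. It is also determined by the near field data of \cite{ORS} recorded for all time, namely the trace on $\pa B\times\R$ of the wave $U$ which equals the Heaviside function $H(t-x\cdot\omega)$ for $t<-1$ (see Section \ref{sec:forward}). So the fixed angle results below apply to each of these data sets.

\subsection{The results}

\begin{definition}
An operator $P$ is \textbf{admissible} if it is of one of the following two kinds.
\begin{enumerate}[(i)]
\item $P=-\rho^{-1}\Delta$, where $\rho$ is measurable, lies between two positive constants, and equals $1$ for $|x|\geq1$.
\item $P=-\Delta_g$, where $g$ is a smooth Riemannian metric on $\R^n$ with $g=I$ for $|x|\geq1$.
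\end{enumerate}
We denote by $\cM_{\rm speed}$ the set of smooth $\rho$ in (i) and by $\cM_{\rm metric}$ the set of $g$ in (ii).
\end{definition}

We identify an operator with its coefficient, and we write $\cM$ when a statement applies to both classes. With the $C^\infty$ topology, $\cM$ is an open subset of an affine Fr\'echet space, and hence a Baire space.

\begin{theorem}[One plane wave determines a generic sound speed]\label{thm:rho}
For each $\omega\in\Sp$ there is a dense $G_\delta$ set $\cG_\omega\subset\cM_{\rm speed}$ with the following property. If $\rho\in\cG_\omega$, if $\rho'$ is \emph{any} admissible coefficient, and if $\cF_\omega(\rho)=\cF_\omega(\rho')$, then $\rho=\rho'$ almost everywhere.
\end{theorem}

A metric has $n(n+1)/2$ components, and \cite{ORS} uses that many plane waves to recognize the Euclidean metric. For a generic metric one wave is enough.

\begin{theorem}[One plane wave determines a generic metric]\label{thm:g}
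For each $\omega\in\Sp$ there is a dense $G_\delta$ set $\cG_\omega\subset\cM_{\rm metric}$ with the following property. If $g\in\cG_\omega$, if $g'$ is \emph{any} metric in $\cM_{\rm metric}$, and if $\cF_\omega(g)=\cF_\omega(g')$, then $g=\Psi^*g'$ for a diffeomorphism $\Psi$ of $\R^n$ which is the identity outside $B$.
\end{theorem}

The sets $\cG_\omega$ are described in Definition \ref{def:G}. For $n\geq3$, some metrics must be excluded in Theorem \ref{thm:g}. Indeed, if $0\neq f\in C_c^\infty(B)$ and
\[
g=e^{f}dx_1^2+e^{-f}dx_2^2+dx_3^2+\dots+dx_n^2,
\]
then $(\Delta_g+k^2)e^{ikx_n}=0$, so this plane wave is not scattered. Yet $g$ is not flat, since $\mathrm{Ric}(\pa_n,\pa_n)=-\frac12(\pa_nf)^2$.

Theorems \ref{thm:rho} and \ref{thm:g} are deduced from a measure theoretic statement. It concerns media which have a simple form in a thin layer next to $\pa B$ and are arbitrary elsewhere.

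\begin{definition}\label{def:coated}
A medium in $\cM$ is \textbf{coated} if there are $b\in(0,1)$ and $C>0$ such that, on $b\leq|x|<1$, we have $\rho(x)=\sigma(|x|)$, respectively $g(x)=\sigma(|x|)I$, where
\[
\sigma(r)\geq 1+e^{-C/(1-r)}.
\]
\end{definition}

Let $\Omega$ be a nonempty open set with $\overline\Omega\subset B$. Let $\eta_1,\eta_2,\ldots\in C_c^\infty(\Omega)$ be real functions, respectively real symmetric matrix functions, whose span is $L^2$ dense among all such functions on $\Omega$, and assume $\sum_j\|\eta_j\|_{C^m}<\infty$ for every $m$. Give $Z=[-1,1]^{\mathbb N}$ the product topology and the product of the uniform probability measures. For $P\in\cM$ and $z\in Z$, let $P_z$ be obtained by adding $\sum_jz_j\eta_j$ to the coefficient of $P$. Let $Z_P$ be the open set of those $z$ for which the new coefficient is positive, respectively positive definite.

\begin{theorem}[Almost sure uniqueness]\label{thm:as}
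If $P\in\cM$ is coated and $\omega\in\Sp$, then $P_z\in\cG_\omega$ for almost every $z\in Z_P$.
\end{theorem}

With $\Omega=B_b$, this says that inside any fixed coating, however weak, uniqueness holds for a prevalent set of media in the sense of \cite{HSY}. One may instead place all the randomness outside the object to be identified.

\begin{corollary}[Every medium, in a weak random layer]\label{cor:layer}
Let $0<\delta<1$. There is a random smooth function $\eta$, supported in $1-\delta\leq|x|\leq1$ and with deterministic bounds on all its derivatives, such that the following holds. For \emph{every} $\rho\in\cM_{\rm speed}$ with $\rho=1$ on $|x|\geq1-\delta$, every $\omega\in\Sp$ and every $\ep\in(0,1)$, almost surely $\rho+\ep\eta\in\cG_\omega$. The same holds for metrics, with a matrix valued $\eta$.
\end{corollary}

The layer need not be known, since it is recovered together with $\rho$. The method also applies to the other classical formally determined scattering problem.

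\begin{theorem}[Backscattering]\label{thm:back}
There is a dense $G_\delta$ set $\cG\subset\cM$ such that, if $P_1,P_2\in\cG$ and
\[
A_1(k,-\omega,\omega)=A_2(k,-\omega,\omega)\qquad\text{for all }k>0,\ \omega\in\Sp,
\]
then $\rho_1=\rho_2$, respectively $g_1=\Psi^*g_2$ for a diffeomorphism $\Psi$ which is the identity outside $B$.
\end{theorem}

We do not prove that $\cF_\omega$ is injective on all of $\cM_{\rm speed}$. Unlike \cite{ORS}, we need measurements for all time, and we obtain no stability estimate. In Theorem \ref{thm:back} both media are generic, whereas in Theorems \ref{thm:rho} and \ref{thm:g} the second medium is arbitrary.

The proofs do not follow wave fronts, which is why caustics and trapping play no role. The data continue meromorphically in $k$, and their poles reveal, outside $B$, each resonant state which the plane wave excites. A transversality argument shows that almost surely all resonances are excited. The main step is to show that the resonant states of a coated medium are complete in $H^2(B)$. The reason is that, deep in the lower half plane, the faint reflection from the outer edge of the coating dominates all scattering from the interior. Green's identity then shows that the two media have the same Dirichlet to Neumann maps.

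\subsection{History}

For the single wave problem with unknown velocity and $n\geq2$, uniqueness and stability near the constant speed are due to Romanov \cite{Rom}, and a different approach was given by Ma, Potenciano-Machado and Salo \cite{MPS}. The rigidity theorems of \cite{ORS} remove the smallness condition when one of the two media is Euclidean, and \cite{ORSlor} contains a Lorentzian version. In \cite{ORSvel}, the same authors compare two non-Euclidean media using finitely many plane waves together with certain complementary solutions. There one medium must satisfy pseudoconvexity, no-caustics and spanning conditions.

More is known for $-\Delta+q$, where the rays are straight lines. The zero potential is determined by one direction \cite{BLM}, and Stefanov \cite{Ste} proved generic local uniqueness. Rakesh and Salo \cite{RS1,RS2} proved that two opposite directions determine $q$. A result for one direction is announced in the preprint \cite{Si}, and the recovery of the support is studied in \cite{HZZZ}. For backscattering, generic local uniqueness for potentials is due to Eskin and Ralston \cite{ER}, and uniqueness for sound speeds near a constant is due to Stefanov and Uhlmann \cite{SU}. The generic results in \cite{Ste,ER} come from analytic Fredholm theory, with the potential treated as a lower order perturbation. They do not compare one potential with all the others.

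There are also results for one measurement with a much richer source than a plane wave, such as pseudorandom noise \cite{HLO} or white noise \cite{HLOS}. On a compact manifold it is a classical observation that, if the spectrum is simple and the source excites every eigenfunction, then one measurement over infinite time yields spectral data. See the introduction of \cite{HLO}, and \cite{FK} for recent results of this type. Our strategy is the analogue of this idea for resonances. The difficulty is that resonant states do not come from a self-adjoint problem and need not be complete. For example, $-\Delta$ on $\R^3$ has none.

Completeness of resonant states in one dimension goes back to Regge \cite{Reg}, and the use of the Phragm\'en--Lindel\"of principle to prove completeness is the method of Keldysh (see \cite{GK}). Proposition \ref{prop:excite} is in the spirit of the generic simplicity theorems of Uhlenbeck \cite{Uhl} and Klopp and Zworski \cite{KZ}, and our excitation condition is the Hautus test \cite{Hau} of control theory. The computation of interior inner products from boundary data in Section \ref{sec:compare} is a form of the Blagoveshchenskii identity (see \cite{KKL}). The last step for sound speeds is Calder\'on's argument \cite{Cal}, and for metrics it is the theorem of Belishev and Kurylev \cite{BK}.

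\subsection{Organization}

Section \ref{sec:two} sets up the forward problem for complex frequencies and shows that almost surely the plane wave excites every resonance. In Section \ref{sec:three} we reduce the theorems to two propositions, on comparison and on completeness, and then prove those. The appendices contain estimates for subharmonic functions and a growth bound used in the completeness proof.

\section{The forward problem and its resonances}\label{sec:two}

\subsection{Notation}

We write admissible operators as $P=-\rho^{-1}\nabla\cdot a\nabla$. For a sound speed $a=I$, and for a metric $\rho=\sqrt{\det g}$ and $a=\rho\,g^{-1}$. The operator $P$ is self-adjoint, nonnegative and injective on $L^2(\R^n,\rho\,dx)$, with domain $H^2(\R^n)$. We use unique continuation freely: a solution of $(P-k^2)u=0$ on a connected open set which vanishes on a nonempty open subset is zero.

Let $\cH=H^2(B)$, and let $\cH^*$ be the space of continuous complex linear functionals on $\cH$. We regard elements of $\cH^*$ as distributions on $\R^n$ supported in $\Bbar$, and we extend elements of $L^2(B)$ by zero. For $u,v\in\cH$, Green's identity is
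\begin{equation}\label{eq:green}
\int_B\rho\,(v\,Pu-u\,Pv)\,dx=W(u,v):=\int_{\pa B}(u\,\pa_rv-v\,\pa_ru)\,dS.
\end{equation}
The letter $Y$ runs over a real orthonormal basis of spherical harmonics, $l$ is the degree of $Y$, and $u_Y(r)=\int_\Sp u(r\theta)Y(\theta)\,d\theta$. In terms of modified Bessel functions, with principal branches, we put
\[
\kappa_l(\zeta)=\zeta^{1-n/2}K_{l+n/2-1}(\zeta),\qquad
\iota_l(\zeta)=\zeta^{1-n/2}I_{l+n/2-1}(\zeta).
\]
The open disc in $\C$ with centre $\zeta$ and radius $r$ is $D(\zeta,r)$. To treat even and odd $n$ together, we take frequencies in the slit plane
\[
\Pi=\C\setminus\{-it:t\geq0\}.
\]

We twice use the Schur complement. Let $S$ be a family of Fredholm operators between Hilbert spaces. Split the domain into the kernel at a base point and a complement. Split the target into a complement of the range at that point and the range. Then the blocks $S_{11},S_{12},S_{21}$ vanish at the base point, and $S_{22}$ is invertible nearby. The finite matrix
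\[
M=S_{11}-S_{12}S_{22}^{-1}S_{21}
\]
has the same corank (codimension of the range) as $S$, and $dM=dS_{11}$ at the base point. If $M$ is invertible, then
\begin{equation}\label{eq:schur}
S^{-1}=\begin{pmatrix}I\\-S_{22}^{-1}S_{21}\end{pmatrix}M^{-1}\begin{pmatrix}I&-S_{12}S_{22}^{-1}\end{pmatrix}
+\begin{pmatrix}0&0\\0&S_{22}^{-1}\end{pmatrix}.
\end{equation}

\subsection{The free resolvent}

For $\im k>0$, the operator $R_0(k)=(-\Delta-k^2)^{-1}$ is convolution with
\[
\frac i4\Big(\frac{k}{2\pi|x|}\Big)^{n/2-1}H^{(1)}_{n/2-1}(k|x|).
\]
This fundamental solution continues holomorphically to $k\in\Pi$, and $R_0(k):H^m_{\rm comp}\to H^{m+2}_{\rm loc}$ for all $m$. We need three classical consequences of the formula (see \cite{DZ} and \cite[Chapter 10]{DLMF}).
\begin{enumerate}
\item[(R1)] For $\chi\in C_c^\infty(\R^n)$, the $L^2$ operator norm of $\chi R_0(k)\chi$ is polynomially bounded on $\{\im k\geq0,\ |k|\geq1\}$.
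\item[(R2)] For $\pm\re k>0$, the kernel of $R_0(k)-R_0(-k)$ is $c_\pm k^{n-2}\int_\Sp e^{ik\theta\cdot(x-y)}\,d\theta$.
\item[(R3)] If $F$ is a distribution supported in $\Bbar$, $k\in\Pi$ and $r>1$, then, with constants $c_l\neq0$,
\[
(R_0(k)F)_Y(r)=c_l\,k^{n-2}\,\kappa_l(-ikr)\int_\Sp F(e_{k,-\theta})\,Y(\theta)\,d\theta.
\]
\end{enumerate}
Since the kernel of $R_0(k)$ is symmetric, Green's identity for $-\Delta$ gives
\begin{equation}\label{eq:outout}
W(R_0(k)F,R_0(k)F')=0,\qquad F,F'\in L^2(B),\ k\in\Pi.
\end{equation}

\subsection{The meromorphic continuation of the forward problem}\label{sec:forward}

Let $P$ be admissible. The coefficients of $Q=P+\Delta$ vanish outside $B$, and we view $Q$ as a map $\cH\to L^2(B)$. The Lippmann--Schwinger operator is
\[
T(k)=I+R_0(k)Q:\ \cH\to\cH,\qquad k\in\Pi.
\]

\begin{proposition}[The forward problem]\label{prop:forward}
The operators $T(k)$ are Fredholm of index zero, and $T(k)^{-1}$ is meromorphic on $\Pi$, with all its poles in $\im k<0$.
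\end{proposition}

\begin{proof}
For $\im k>0$ put $R(k)=(P-k^2)^{-1}$. The identities $R_0-R=R_0QR=RQR_0$ give
\begin{equation}\label{eq:TR}
T(k)^{-1}=I-R(k)Q,\qquad T(k)^{-1}R_0(k)=R(k)\quad\text{on }B.
\end{equation}
For any $k\in\Pi$ we have
\begin{equation}\label{eq:smoothing}
(1-\Delta)(R_0(k)-R_0(i))=(1+k^2)R_0(k).
\end{equation}
So $R_0(k)-R_0(i)$ maps $L^2(B)$ to $H^4(B)$, and $T(k)-T(i)$ is compact. The analytic Fredholm theorem now applies. If $k\neq0$ is real and $T(k)\phi=0$, then $-R_0(k)Q\phi$ extends $\phi$ to an outgoing solution of $(P-k^2)\phi=0$. It vanishes by Rellich's theorem and unique continuation.
\end{proof}

We call the poles of $T(k)^{-1}$ in $\Pi$ \textbf{resonances}. The total field and the amplitude continue meromorphically to $\Pi$ through the formulas
\begin{gather}
u(k,\omega)|_B=T(k)^{-1}e_{k,\omega},\qquad u(k,\omega)=e_{k,\omega}-R_0(k)Qu(k,\omega)\ \text{ on }\R^n,\label{eq:u}\\
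A(k,\theta,\omega)=-\int_Be_{k,-\theta}\,Qu(k,\omega)\,dx=W(u(k,\omega),e_{k,-\theta}).\label{eq:A}
\end{gather}
We have $\overline{u(k,\omega)}=u(-\bar k,\omega)$. Expanding $W(u(k,\omega),u(k,\theta))=0$ with the help of \eqref{eq:outout} gives the reciprocity relation
\begin{equation}\label{eq:recip}
A(k,-\theta,\omega)=A(k,-\omega,\theta).
\end{equation}

For $\im k>0$, the Fourier--Laplace transform in $t$ of the wave $U$ of Section 1.1 is $(i/k)u(k,\omega)$. The function $u-e_{k,\omega}$ is the unique square integrable solution of the exterior Dirichlet problem with its boundary values. Hence $U|_{\pa B\times\R}$ determines $A(k,\cdot,\omega)$ for $\im k>0$, and so it determines $\cF_\omega(P)$.

\begin{lemma}\label{lem:dual}
Let $P\in\cM$, $k\in\Pi$, $\nu\in\cH^*$, and $v=\rho^{-1}R_0(k)\nu\in L^2_{\rm loc}(\R^n)$. Then
\[
\rho\,(P-k^2)v=\nu\circ T(k)\qquad\text{on }\R^n.
\]
If $\nu\neq0$ and $\nu\circ T(k)=0$, then $v$ is a nonzero smooth solution of $(P-k^2)v=0$, and the real analytic function $\omega\mapsto\nu(e_{k,\omega})$ does not vanish identically on $\Sp$.
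\end{lemma}

\begin{proof}
For $\psi\in C_c^\infty(\R^n)$ we have
\[
\int\rho\,v\,(P-k^2)\psi\,dx=\nu\big(R_0(k)(-\Delta-k^2+Q)\psi\big)=\nu(T(k)\psi).
\]
If $\nu\neq0$ then $v\neq0$, because $(-\Delta-k^2)(\rho v)=\nu$. If also $\nu\circ T(k)=0$ and $\nu(e_{k,\omega})=0$ for all $\omega$, then $v$ vanishes outside $\Bbar$ by (R3), which contradicts unique continuation.
\end{proof}

\subsection{The excitation condition}

\begin{definition}\label{def:G}
Let $P\in\cM$ and $\omega\in\Sp$.
\begin{enumerate}[(a)]
\item The direction $\omega$ \textbf{excites} $P$ if $\Ran T(k)+\C e_{k,\omega}=\cH$ for every $k\in\Pi$.
\item The operator $P$ is \textbf{complete} if the only $\mu\in\cH^*$ for which $\mu\circ T(k)^{-1}$ is holomorphic on $\Pi$ is $\mu=0$.
\item $\cG_\omega$ is the set of complete $P\in\cM$ which are excited by $\omega$.
\end{enumerate}
\end{definition}

By the Hahn--Banach theorem, (b) says that the generalized resonant states, that is, the ranges of the negative Laurent coefficients of $T(k)^{-1}$, span a dense subspace of $\cH$. Condition (a) implies that every $T(k)$ has corank at most one. As there are countably many resonances, Lemma \ref{lem:dual} shows that each element of $\cG_\omega$ also lies in $\cG_{\omega'}$ for almost every $\omega'$.

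\begin{proposition}\label{prop:excite}
For every $P\in\cM$ and $\omega\in\Sp$, the direction $\omega$ excites $P_z$ for almost every $z\in Z_P$.
\end{proposition}

\begin{proof}
Consider the Fredholm operators of index one
\[
S(z,k):\cH\oplus\C\to\cH,\qquad S(z,k)(\psi,c)=T_z(k)\psi+c\,e_{k,\omega}.
\]
For $d\geq1$, let $\Gamma_d\subset Z_P\times\Pi$ be the set where $S$ has corank exactly $d$. Since $Z_P\times\Pi$ has a countable base, it suffices to show that each $(z^0,k_0)\in\Gamma_d$ has a neighbourhood in $\Gamma_d$ whose projection to $Z$ is a null set.

Choose $\nu\neq0$ in $\cH^*$ annihilating the range of $S(z^0,k_0)$. The kernel has dimension $d+1\geq2$, so it contains independent vectors $\xi_m=(\psi_m,c_m)$, $m=1,2$. Let $M(z,k)$ be the Schur complement based at $(z^0,k_0)$, and put $f_m(z,k)=\nu(M(z,k)\xi_m)$. These functions are holomorphic in $k$ and in any finite set of the $z_j$, and they and their derivatives are continuous in $(z,k)$. Near the base point we have $M=0$, and hence $f_1=f_2=0$, on $\Gamma_d$. At the base point,
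\[
\pa_{z_j}f_m=\nu\big((\pa_{z_j}T)\psi_m\big).
\]

We claim that the sequences $(\pa_{z_j}f_1)_j$ and $(\pa_{z_j}f_2)_j$ are linearly independent over $\C$. Otherwise there is a nonzero $(\psi,c)$ in the kernel with $\nu((\pa_{z_j}T)\psi)=0$ for all $j$. Necessarily $\psi\neq0$. Applying $-\Delta-k_0^2$ to $T\psi+c\,e_{k_0,\omega}=0$ shows that $(P_{z^0}-k_0^2)\psi=0$ on $B$. By Lemma \ref{lem:dual}, $\phi=\rho^{-1}R_0(k_0)\nu$ is also a nonzero solution of this equation. Here and in the rest of this step the coefficients are those of $P_{z^0}$. By unique continuation, and because $k_0\neq0$, the zero sets of $\phi,\psi,d\phi,d\psi$ are nowhere dense in $B$.

Denote $\pa_{z_j}$ by a dot. Differentiating $\rho P=-\nabla\cdot a\nabla$, we get
\[
0=\nu(\dot T\psi)=\int\rho\,\phi\,\dot P\psi\,dx=\int_\Omega\big(\dot a\nabla\phi\cdot\nabla\psi-k_0^2\,\dot\rho\,\phi\psi\big)\,dx.
\]
For sound speeds $\dot a=0$ and $\dot\rho=\eta_j$. Hence $\phi\psi=0$ on $\Omega$, which is impossible. For metrics, $\dot\rho=\frac12\rho\operatorname{tr}(g^{-1}\eta_j)$ and $\dot a=\dot\rho\,g^{-1}-\rho\,g^{-1}\eta_jg^{-1}$. Hence
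\[
d\phi\otimes d\psi+d\psi\otimes d\phi=\big(g^{-1}(d\phi,d\psi)-k_0^2\phi\psi\big)\,g\qquad\text{on }\Omega.
\]
If $n=2$, taking the trace gives $\phi\psi=0$. If $n\geq3$, the left side has rank at most two, so both sides vanish, and at each point $d\phi=0$ or $d\psi=0$. Both conclusions are impossible, and the claim follows.

So there are indices $i,j$ and a compact neighbourhood $\mathcal N$ of $(z^0,k_0)$ on which the Jacobian $\pa(f_1,f_2)/\pa(z_i,z_j)$ is invertible. The projection of $\mathcal N\cap\{f_1=f_2=0\}$ to $Z$ is compact. Fix all coordinates except $z_i,z_j$. By the holomorphic implicit function theorem, the corresponding slice of this projection is covered by finitely many sets $\zeta(D)\cap\R^2$, where $D$ is a disc and $\zeta:D\to\C^2$ is holomorphic. If $\zeta$ is constant, such a set has at most one point. Otherwise $\{k\in D:\im\zeta(k)=0\}$ has area zero, and so does its image under the smooth map $\re\zeta:D\to\R^2$. Thus every slice is null, and Fubini's theorem completes the proof.
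\end{proof}

\section{Proofs of the theorems}\label{sec:three}

The theorems follow from Proposition \ref{prop:excite} and the next two propositions. The first shows that only the poles and principal parts of the data matter.

\begin{proposition}[Comparison]\label{prop:compare}
Let $P_1\in\cG_\omega$, and let $P_2$ be an admissible operator of the same kind. Suppose that, for each $\theta\in\Sp$, the function $A_1(k,\theta,\omega)-A_2(k,\theta,\omega)$ has no poles in $\Pi$. Then $\rho_1=\rho_2$, respectively $g_1=\Psi^*g_2$ for a diffeomorphism $\Psi$ which is the identity outside $B$.
\end{proposition}

\begin{proposition}[Completeness of resonant states]\label{prop:complete}
Every coated $P\in\cM$ is complete.
\end{proposition}

We derive the theorems first. The two propositions are proved in Sections \ref{sec:compare} and \ref{sec:complete}.

\subsection{Proof of Theorem \ref{thm:as} and Corollary \ref{cor:layer}}

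Since $\overline\Omega\subset B$, each $P_z$ with $z\in Z_P$ is coated, possibly with a larger $b$. So Theorem \ref{thm:as} follows from Propositions \ref{prop:excite} and \ref{prop:complete}.

For the corollary, take $\Omega=\{1-\delta<|x|<1-\delta/2\}$ and scale the $\eta_j$ so that $\|\eta_j\|_{C^j}\leq2^{-j}$. Choose a smooth $\chi\geq0$ with $\chi(r)=0$ for $r\leq1-\delta/2$ and $\chi(r)=1$ for $r\geq1-\delta/4$. Let $\eta_0(x)=\chi(|x|)e^{-1/(1-|x|)}$ in $B$ and $\eta_0=0$ outside $B$; for metrics, multiply $\eta_0$ by $I$. Put $\eta=\eta_0+\sum_{j\geq1}z_j\eta_j$. The medium $\rho+\ep\eta_0$, respectively $g+\ep\eta_0$, is coated, and it stays positive under all the perturbations $\ep\sum z_j\eta_j$. Now apply Theorem \ref{thm:as}.

\subsection{Proof of Theorems \ref{thm:rho} and \ref{thm:g}}

If two media have the same data, then $A_1(\cdot,\cdot,\omega)-A_2(\cdot,\cdot,\omega)$ vanishes for all $k\in\Pi$ by continuation. So Proposition \ref{prop:compare} gives the asserted uniqueness for the elements of $\cG_\omega$. It remains to show that $\cG_\omega$ is a dense $G_\delta$ set.

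The operator $T(k)$ is norm continuous in $(P,k)\in\cM\times\Pi$, and surjectivity is an open condition. Hence the set of $P$ satisfying Definition \ref{def:G}(a) for all $k$ in a given compact subset of $\Pi$ is open. So (a) defines a $G_\delta$ set.

Let $\mathcal Y(P)$ be the span of the vectors $\oint_\Gamma k^mT(k)^{-1}\psi\,dk$, where $m\geq0$, $\psi\in\cH$, and $\Gamma$ is the boundary of a closed disc in $\Pi$ and contains no resonance. Then $P$ is complete exactly when $\mathcal Y(P)$ is dense in $\cH$. Each such vector is defined for all media near $P$ and depends continuously on the medium. Hence, if $\{\psi_i\}$ is a countable dense subset of $\cH$, the sets $\{P:\operatorname{dist}(\psi_i,\mathcal Y(P))<1/j\}$ are open. Their intersection is the set of complete media.

Finally, for any medium in $\cM$, the function $\rho-1$, respectively $g-I$, vanishes to infinite order on $\pa B$. Multiplying it by cutoff functions, we approximate the medium in $C^\infty$ by media which are Euclidean near $\pa B$. These lie in the closure of $\cG_\omega$ by Corollary \ref{cor:layer}.

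\subsection{Proof of Theorem \ref{thm:back}}

Take $\cG=\cG_{\omega_0}$ for any fixed $\omega_0$. By Proposition \ref{prop:compare}, it suffices to show that $A_1-A_2$ has no poles in $\Pi$.

Let $k_0$ be a resonance of some $P\in\cG$. The kernel and cokernel of $T(k_0)$ are one dimensional. By \eqref{eq:schur}, near $k_0$,
\[
T(k)^{-1}=(k-k_0)^{-p}\,\xi(k)\otimes\nu(k)+\text{holomorphic},
\]
where $p\geq1$, the functions $\xi$ and $\nu$ are holomorphic, $\xi(k_0)$ spans the kernel of $T(k_0)$, and $\nu(k_0)\neq0$ annihilates its range. Put $F(k,\theta,\omega)=(k-k_0)^pA(k,-\theta,\omega)$, and let $\equiv$ denote equality modulo $(k-k_0)^p$. By \eqref{eq:u} and \eqref{eq:A},
\[
F(k,\theta,\omega)\equiv f(k,\theta)\,h(k,\omega),\qquad f=-\int_Be_{k,\theta}\,Q\xi(k)\,dx,\qquad h=\nu(k)(e_{k,\omega}).
\]
The function $h(k_0,\cdot)$ is not identically zero, by Lemma \ref{lem:dual}. Nor is $f(k_0,\cdot)$, since otherwise $-R_0(k_0)Q\xi(k_0)$ would, by (R3), extend $\xi(k_0)$ to a compactly supported solution. Both functions are real analytic on $\Sp$. So $A(k,-\omega,\omega)$ has a pole of order exactly $p$ at $k_0$ for an open dense set of $\omega$. Moreover, \eqref{eq:recip} gives
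\begin{equation}\label{eq:square}
F(k,\theta,\omega)^2=F(k,\theta,\omega)F(k,\omega,\theta)\equiv F(k,\theta,\theta)\,F(k,\omega,\omega).
\end{equation}

Now let $P_1,P_2\in\cG$ have the same backscattering data. By the above they have the same resonances $k_0$, with the same orders $p$, and \eqref{eq:square} gives $(F_1-F_2)(F_1+F_2)\equiv0$. At $k=k_0$, the real analytic function $F_1+F_2$ on $\Sp\times\Sp$ equals $2F_1$ on the diagonal, so it is nonzero on a dense set. Therefore $F_1\equiv F_2$ on that set, and by continuity everywhere. This says that $A_1-A_2$ is holomorphic at $k_0$.

\subsection{Proof of Proposition \ref{prop:compare}}\label{sec:compare}

Write $u_j(k)=u_j(k,\omega)$ and
\[
d(k)=u_1(k)-u_2(k)=R_0(k)\big(Q_2u_2(k)-Q_1u_1(k)\big).
\]
This is a meromorphic function with values in $H^2_{\rm loc}(\R^n)$. By (R3), \eqref{eq:A} and the hypothesis, each $d(k)_Y(r)$ with $r>1$ is holomorphic on $\Pi$. So the negative Laurent coefficients of $d$ vanish outside $B$, and the Cauchy data of $d(k)$ on $\pa B$ are holomorphic on $\Pi$.

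Let $\cX\subset\cH\times\cH$ be the linear span of the pairs
\[
\Res_{k=k_0}\,k^m\,(u_1(k),u_2(k)),\qquad m\geq0,\quad k_0\in\Pi,\quad \im k_0<0.
\]
We claim that, for $(\phi_1,\phi_2)\in\cX$,
\begin{gather}
\phi_1,\phi_2\text{ have the same Cauchy data, and }(P_1\phi_1,P_2\phi_2)\in\cX,\label{eq:X1}\\
\int_B\rho_1|\phi_1|^2\,dx=\int_B\rho_2|\phi_2|^2\,dx,\label{eq:X2}
\end{gather}
and that
\begin{equation}\label{eq:X3}
\{\phi_1:(\phi_1,\phi_2)\in\cX\}\ \text{ is dense in }\cH.
\end{equation}
Property \eqref{eq:X1} follows from the previous paragraph and from $P_ju_j=k^2u_j$.

\medskip\noindent\underline{Proof of \eqref{eq:X2}}

Put
\[
J(k,k')=\int_B\big(\rho_1u_1(k)u_1(k')-\rho_2u_2(k)u_2(k')\big)\,dx.
\]
By \eqref{eq:outout}, for $j=1,2$ we have $W(u_j(k),d(k))=W(e_{k,\omega},d(k))=:w(k)$, and $w$ is holomorphic on $\Pi$. By \eqref{eq:green},
\begin{align*}
(k^2-k'^2)J(k,k')&=W(d(k),u_1(k'))+W(u_2(k),d(k'))\\
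&=W\big(d(k)-d(k'),u_1(k')\big)+W\big(u_2(k),d(k')-d(k)\big)+\big(w(k)-w(k')\big).
\end{align*}
Divide by $k^2-k'^2$, and note that $k+k'\neq0$ when both variables are in the lower half plane. There the first quotient is holomorphic in $k$, the second in $k'$, and the third in both. Hence the integral of $k^mk'^{m'}J(k,k')$ over a product of two small circles, avoiding the poles, is zero. This means that
\[
\int_B\rho_1\phi_1\psi_1\,dx=\int_B\rho_2\phi_2\psi_2\,dx\qquad\text{for all }(\phi_1,\phi_2),(\psi_1,\psi_2)\in\cX.
\]
Since $\overline{u_j(k)}=u_j(-\bar k)$, the space $\cX$ is closed under complex conjugation, and \eqref{eq:X2} follows.

\medskip\noindent\underline{Proof of \eqref{eq:X3}}

Let $\mu\in\cH^*$ annihilate all the $\phi_1$. Then $\mu(u_1(k))=(\mu\circ T_1(k)^{-1})(e_{k,\omega})$ is holomorphic on $\Pi$. Suppose that $\mu\circ T_1(k)^{-1}$ has a pole at $k_0$, with leading coefficient $\nu\neq0$. Then $\nu\circ T_1(k_0)=0$ and $\nu(e_{k_0,\omega})=0$, which is impossible because $\omega$ excites $P_1$. So there are no poles, and $\mu=0$ because $P_1$ is complete.

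\medskip\noindent\underline{Conclusion}

Let $\lambda<0$, and let $v_j\in\cH$ solve $(P_j-\lambda)v_j=0$ in $B$, with arbitrary smooth boundary values. By \eqref{eq:X3}, choose a sequence of pairs $(\phi_1,\phi_2)\in\cX$ with $\phi_1\to v_1$ in $\cH$. Then $(P_1-\lambda)\phi_1\to0$ in $L^2(B)$. By \eqref{eq:X1} and \eqref{eq:X2}, also $(P_2-\lambda)\phi_2\to0$. Hence
\begin{equation}\label{eq:Wzero}
W(v_1,v_2)=\lim W(\phi_1,v_2)=\lim W(\phi_2,v_2)=\lim\int_B\rho_2\,v_2\,(P_2-\lambda)\phi_2\,dx=0.
\end{equation}

For sound speeds, $W(v_1,v_2)=\lambda\int_B(\rho_1-\rho_2)v_1v_2\,dx$. Divide by $\lambda$ and let $\lambda\to0$ with the boundary values fixed. We find that $\rho_1-\rho_2$ is orthogonal to all products of two harmonic functions which are smooth on $\Bbar$. Take the functions $e^{(i\xi\pm\xi')\cdot x/2}$ with $\xi'\perp\xi$ and $|\xi'|=|\xi|$. This shows that the Fourier transform of $\rho_1-\rho_2$ vanishes.

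For metrics, let $\Lambda_j(\lambda)$ be the Dirichlet to Neumann map of $P_j-\lambda$ on $B$. These maps are symmetric, so \eqref{eq:Wzero} gives $\Lambda_1(\lambda)=\Lambda_2(\lambda)$ for $\lambda<0$, and then as meromorphic functions on $\C$. Their poles and residues determine the boundary spectral data. These data are the Dirichlet eigenvalues and the normal derivatives on $\pa B$ of an orthonormal basis of eigenfunctions, up to the choice of that basis. The theorem of Belishev and Kurylev (\cite{BK}, see also \cite{KKL}) states that two smooth compact connected Riemannian manifolds with a common boundary and the same boundary spectral data are isometric, by a map fixing the boundary. So there is an isometry $\Psi:(\Bbar,g_1)\to(\Bbar,g_2)$ with $\Psi|_{\pa B}=\mathrm{Id}$.

Near $\pa B$, the map $\Psi$ takes the normal geodesics of $g_1$ to those of $g_2$, preserving arc length. This description defines a smooth map on a two-sided neighbourhood of $\pa B$, and that map is the identity outside $B$. Hence $\Psi$, extended by the identity, is a diffeomorphism of $\R^n$.

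\subsection{Proof of Proposition \ref{prop:complete}}\label{sec:complete}

Let $b$ be as in Definition \ref{def:coated}. On $r=|x|\geq b$ we have $\rho=\rho(r)$ and $a=\gamma(r)I$, where
\begin{equation}\label{eq:coat}
\gamma\geq1,\qquad \rho(r)-1\geq e^{-C/(1-r)}\quad\text{for }b\leq r<1.
\end{equation}
Indeed, $(\rho,\gamma)=(\sigma,1)$ for sound speeds and $(\rho,\gamma)=(\sigma^{n/2},\sigma^{n/2-1})$ for metrics.

Suppose that $\mu\in\cH^*$ and that $\mu_k=\mu\circ T(k)^{-1}$ is holomorphic on $\Pi$. Define
\[
v(k)=\rho^{-1}R_0(k)\mu_k,\qquad V(k)=v(k)-v(-k)\quad(\re k\neq0).
\]
By Lemma \ref{lem:dual}, $\rho(P-k^2)v(k)=\mu$. So $V(k)$ is a smooth solution of $(P-k^2)V=0$ on $\R^n$. By \eqref{eq:TR},
\begin{equation}\label{eq:vR}
\int\rho\,v(k)\,\psi\,dx=\mu(R(k)\psi),\qquad \psi\in C_c^\infty(\R^n),\ \im k>0.
\end{equation}
We will show that $V(k)$ is exponentially small on $B_b$ for most $k$ away from the real axis, and deduce that $V=0$.

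Fix angles $0<\vartheta<\vartheta'<\pi/2$. For large $R$, put
\[
\Sigma=\{R/2\leq|s|\leq2R,\ |\arg s|\leq\vartheta\},\qquad
\Sigma'=\{R/4<|s|<4R,\ |\arg s|<\vartheta'\},\qquad L=l+R.
\]
Constants $C,c>0$ below do not depend on $R$, $l\geq0$ or $s\in\Sigma'$.

\medskip\noindent\underline{Step 1. The radial equation}

For $r\geq b$, the coefficients $y=w_Y$ of a solution of $(P+s^2)w=0$ satisfy
\begin{equation}\label{eq:ode}
(py')'=qy,\qquad p=r^{n-1}\gamma,\qquad q=l(l+n-2)r^{n-3}\gamma+s^2r^{n-1}\rho.
\end{equation}
Let $y_+$ be the solution which equals $\kappa_l(sr)$ for $r\geq1$, and let $y_D$ be the solution with $y_D(b)=0$ and $py_D'(b)=1$. Let $y_0=\iota_l(sr)$. This is the solution of the free equation, with $\rho=\gamma=1$, which is regular at the origin. For each of the three, write $m=py'/y$ with the corresponding subscript, using the free coefficients for $y_0$.

\begin{lemma}\label{lem:ode}
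There is $c_0>0$ such that the following hold for large $R$, all $l\geq0$ and all $s\in\Sigma'$. Put $\hat s=s/|s|$.
\begin{enumerate}[(a)]
\item Let $m$ be $m_0(1)$, or $m_D(r)$ with $(1+b)/2\leq r\leq1$, or $-m_+(r)$ with $b\leq r\leq2$. Then $|m|\leq CL$ and $\re(m/\hat s)\geq cL$.
\item $|y_D(1)|\geq e^{2c_0L}$, \ $|y_+(1)|\leq C|y_+(b)|$, \ and \ $|y_+(1)|^2\leq CL\int_1^2|y_+|^2\,dr$.
\item If $s$ is real, then $m_D(1)-m_0(1)\geq e^{-C\sqrt L}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a nonzero solution $y$ of \eqref{eq:ode} or of the free equation, put
\[
\cE=|py'|^2+L^2|y|^2,\qquad \Phi=\re(py'\,\bar y/\hat s).
\]
We have $\re(1/\hat s)\geq c$ and $\re(s^2/\hat s)\geq cR^2$. So
\[
\Phi'=\re(1/\hat s)\,p|y'|^2+\re(q/\hat s)\,|y|^2>0,
\]
and on $[b,3]$ we have
\begin{equation}\label{eq:flux}
\Phi'\geq c\,\cE,\qquad |\Phi|\leq\cE/L,\qquad |\cE'|\leq CL\,\cE.
\end{equation}
The last inequality shows that $\cE$ varies by a bounded factor on intervals of length $1/L$.

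The function $\Phi$ vanishes at $r=0$ for $y_0$, at $r=b$ for $y_D$, and at $r=\infty$ for $y_+$. So it is positive for the first two and negative for the third. Integrate $\Phi'\geq c\,\cE$ over $[r-1/L,r]$ in the first two cases and over $[r,r+1/L]$ in the third. This gives $|\Phi(r)|\geq c\,\cE(r)/L$ at the points listed in (a). In particular $y(r)\neq0$, and dividing by $|y(r)|^2$ gives
\[
\re(m/\hat s)\geq c\,(|m|^2+L^2)/L.
\]
This proves (a). It also shows that $|\Phi|$ is comparable to $L|y|^2$ at these points.

For $y_D$ we have $\Phi(b+1/L)\geq c/L$ and $\Phi'\geq cL\Phi$, by \eqref{eq:flux}. This gives the first bound in (b). The second holds because $|\Phi|$ decreases for $y_+$. The third holds because $|y_+'|\leq CL|y_+|$ on $[1,2]$.

Finally, let $s$ be real and $y=y_D/y_D(1)$, extended by zero to $r<b$. Then
\[
m_D(1)=\int_b^1(py'^2+qy^2)\,dr.
\]
By the Dirichlet principle, $m_0(1)$ is at most the same integral with the free coefficients. Since $\gamma\geq1$, we get
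\[
m_D(1)-m_0(1)\geq s^2\int_b^1(\rho-1)\,y^2\,r^{n-1}\,dr.
\]
By (a), $y(r)\geq e^{-CL(1-r)}$ for $r\geq(1+b)/2$. Restrict the integral to $L^{-1/2}\leq1-r\leq2L^{-1/2}$ and use \eqref{eq:coat} to obtain (c).
\end{proof}

\noindent\underline{Step 2. The outgoing solution in the lower half plane}

Let $s\in\Sigma'$ be nonreal. By (R3), for $r>1$, the function $v(is)_Y$ is a multiple of $\kappa_l(sr)$, and $v(-is)_Y$ is a multiple of $\kappa_l(-sr)$. We use the connection formula \cite[10.34.2]{DLMF}
\[
K_\nu(e^{\pm i\pi}\zeta)=e^{\mp i\pi\nu}K_\nu(\zeta)\mp i\pi I_\nu(\zeta).
\]
It shows that $\kappa_l(-sr)$ is a multiple of $y_0+\tau y_+$ for $r\geq1$, where $\tau\neq0$ depends only on $n$, $l$ and the sign of $\im s$.

Fix either value of $\tau$. For all $s\in\Sigma'$, let $y_-$ be the solution of \eqref{eq:ode} which equals $y_0+\tau y_+$ for $r\geq1$. With $m_0,m_D,m_+$ evaluated at $r=1$, define
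\[
\beta=\frac{m_D-m_0}{m_D-m_+},\qquad X=\tau\,\frac{\kappa_l(s)}{\iota_l(s)}.
\]
By Lemma \ref{lem:ode}(a), these functions are holomorphic on $\Sigma'$, $X$ has no zeros, and $|\beta|\leq C_0$ for a constant $C_0$. The Wronskian $[y,\tilde y]=p(y\tilde y'-y'\tilde y)$ of two solutions of \eqref{eq:ode} is constant. Evaluating at $r=b$ and $r=1$ gives
\begin{align*}
y_-(b)=[y_-,y_D]&=y_0(1)\,y_D(1)\,(m_D-m_+)(\beta+X),\\
[y_+,y_-]&=y_0(1)\,y_+(1)\,(m_0-m_+).
\end{align*}
So Lemma \ref{lem:ode} gives the implication
\begin{equation}\label{eq:eps}
|\beta+X|\geq e^{-c_0L}\quad\Longrightarrow\quad
\ep_l:=\frac{[y_+,y_-]}{y_+(1)\,y_-(b)}\ \text{ satisfies }\ |\ep_l|\leq Ce^{-c_0L}.
\end{equation}
The coating makes $\beta$ vary at a subexponential rate, whereas $X$ varies at an exponential rate. The next lemma uses this to show that they seldom cancel.

\begin{lemma}\label{lem:bad}
The set of $s\in\Sigma$ with $|\beta+X|<e^{-c_0L}$ has area at most $C\exp(-cL^{1/4})$.
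\end{lemma}

\begin{proof}
We use the variable $t=s/R$, in which $\Sigma$ and $\Sigma'$ become fixed sets. This changes areas by the factor $R^2\leq L^2$, which can be absorbed in the bound. Let $E$ be the set in question, in the $t$ variable.

By Lemma \ref{lem:ode}(a),(c), we have $|\beta|\geq e^{-C\sqrt L}$ at $t=1$. Lemma \ref{lem:cartan}, with $M=C\sqrt L$, shows that the part of $E$ where $|\beta|\leq2\exp(-L^{3/4})$ has area at most $C\exp(-cL^{1/4})$. On the remaining part $E'$ we have
\begin{equation}\label{eq:Xsize}
\exp(-L^{3/4})\leq|X|\leq C_0+1.
\end{equation}
Since $\pa_s\log X=(m_+-m_0)/s$, Lemma \ref{lem:ode}(a) gives
\[
|\pa_t\log X|\leq CL,\qquad \re\,\pa_t\log X\leq-c_1L,
\]
with $c_1>0$. Put $h=2c_1^{-1}L^{-1/4}$. Let $t_0\in E'$ and $t_1=t_0-h$. For large $R$, the disc $D(t_1,4h)$ lies in $\Sigma'/R$. By \eqref{eq:Xsize}, $|X(t_1)|\geq\exp(L^{3/4})$, so $|\beta+X|\geq1$ at $t_1$. Also $|\beta+X|\leq\exp(CL^{3/4})$ on $D(t_1,4h)$. Rescale this disc to a fixed one and apply Lemma \ref{lem:cartan} with $M=CL^{3/4}$. We obtain
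\[
\operatorname{area}(E\cap D(t_0,h))\leq\operatorname{area}(E\cap D(t_1,2h))\leq Ch^2\exp(-cL^{1/4}).
\]
The set $E'$ is covered by $O(h^{-2})$ discs $D(t_0,h)$ with $t_0\in E'$, and the lemma follows.
\end{proof}

Let $E_R$ be the union of these sets over all $l\geq0$ and both values of $\tau$. Then
\begin{equation}\label{eq:ER}
\operatorname{area}(E_R)\leq C\exp(-cR^{1/4}).
\end{equation}

\noindent\underline{Step 3. The estimate on $B_b$}

We claim that
\begin{equation}\label{eq:Vsmall}
\|V(\pm is)\|_{L^2(B_b)}\leq Ce^{-c_0R},\qquad s\in\Sigma\setminus(E_R\cup\R).
\end{equation}
Put $w=V(-is)=v(-is)-v(is)$. For each $Y$ there are constants $\alpha_\pm$ with $v(\pm is)_Y=\alpha_\pm y_\pm$ on $r>1$. Since $w$ solves the homogeneous equation on all of $\R^n$, we have $w_Y=\alpha_-y_--\alpha_+y_+$ for all $r\geq b$. Hence
\[
[y_+,w_Y]=\alpha_-[y_+,y_-],\qquad \alpha_-=\frac{w_Y(b)+\alpha_+y_+(b)}{y_-(b)}.
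\]
Dividing by $y_+(b)$, we obtain the boundary condition
\begin{equation}\label{eq:robin}
pw_Y'(b)=m_+(b)\,w_Y(b)+\ep_l\Big(\frac{y_+(1)}{y_+(b)}\,w_Y(b)+\alpha_+y_+(1)\Big).
\end{equation}
On the other hand, integration by parts on $B_b$ gives
\[
\int_{B_b}\big(a\nabla w\cdot\nabla\bar w+s^2\rho|w|^2\big)\,dx=\sum_Ypw_Y'(b)\,\overline{w_Y(b)}.
\]
Divide by $\hat s$, take real parts and insert \eqref{eq:robin}. By Lemma \ref{lem:ode}(a),(b),
\[
\|w\|_{L^2(B_b)}^2+\sum_YL\,|w_Y(b)|^2\leq C\sum_Y|\ep_l|\Big(|w_Y(b)|^2+|\alpha_+y_+(1)|\,|w_Y(b)|\Big).
\]
Only the positivity of $\rho$ and $a$ in $B_b$ was used here. By \eqref{eq:eps}, for large $R$ the terms containing $w_Y(b)$ can be absorbed on the left. With the last bound in Lemma \ref{lem:ode}(b), this leaves
\[
\|w\|^2_{L^2(B_b)}\leq Ce^{-2c_0R}\sum_YL^{-1}|\alpha_+y_+(1)|^2\leq Ce^{-2c_0R}\,\|v(is)\|^2_{L^2(\R^n)}.
\]
By the spectral theorem, $(P+s^2)^{-1}:L^2\to H^2$ is uniformly bounded for $s\in\Sigma$. So \eqref{eq:vR} gives $\|v(is)\|_{L^2}\leq C$, and \eqref{eq:Vsmall} is proved.

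\medskip\noindent\underline{Step 4. Conclusion}

Fix $\psi\in C_c^\infty(B_b)$. The function
\[
f(k)=\int\rho\,V(k)\,\psi\,dx=\mu_k(R_0(k)\psi)-\mu_{-k}(R_0(-k)\psi)
\]
is holomorphic for $\re k>0$. By (R1), (R2) and Proposition \ref{prop:growth}, there is $N\geq1$ such that
\begin{equation}\label{eq:order}
\log|f(k)|\leq C|k|^N,\qquad \re k\geq10.
\end{equation}
Choose $0<\alpha<\pi/(2N)$, and take $\vartheta=\pi/2-\alpha/2$ in the preceding steps.

Let $\re k\geq11$ and $|\arg k|\geq\alpha$, with $R=|k|$ large. Then the disc $D(k,1)$ lies in $i\Sigma$ or in $-i\Sigma$, and it does not meet the imaginary axis. Apply the sub-mean value inequality to $\log|f|$ on this disc. Use \eqref{eq:Vsmall} outside $\pm iE_R$, and use \eqref{eq:order} and \eqref{eq:ER} on $\pm iE_R$. The result is
\[
\log|f(k)|\leq-\tfrac12c_0R+CR^N\exp(-cR^{1/4})\leq-\tfrac14c_0|k|.
\]
The remaining region $\{\re k\geq11,\ |\arg k|\leq\alpha\}$ has opening less than $\pi/N$. So $f$ is bounded there, by \eqref{eq:order} and the Phragm\'en--Lindel\"of principle. Thus $f$ is bounded on the half plane $\re k\geq11$ and decays exponentially along its boundary. A nonzero bounded holomorphic function on that half plane satisfies $\int\log|f(11+it)|\,(1+t^2)^{-1}dt>-\infty$. Hence $f=0$.

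So $V(k)=0$ on $B_b$ for $\re k>0$, and by unique continuation $V(k)=0$ on $\R^n$. Let $\psi\in C_c^\infty(\R^n)$. By \eqref{eq:vR}, the function $\lambda\mapsto\mu((P-\lambda)^{-1}\psi)$ extends continuously to $(0,\infty)$ from above and from below, and $V=0$ says that the two limits agree. Stone's formula, applied in the domain $H^2(\R^n)$ of $P$, gives
\[
\mu\big(\mathbf 1_{[\delta,1/\delta]}(P)\psi\big)=0
\]
whenever $\delta$ and $1/\delta$ are not eigenvalues. Since $P$ is nonnegative and injective, $\mathbf 1_{[\delta,1/\delta]}(P)\psi\to\psi$ in $H^2$ as $\delta\to0$. Therefore $\mu=0$, and Proposition \ref{prop:complete} is proved.

\appendix

\section{Estimates for subharmonic functions}

Let $D=D(\zeta,r)$, and write $jD=D(\zeta,jr)$. If $w\leq0$ is subharmonic on $5D$, then
\begin{equation}\label{eq:chain}
\int_{3D}|w|\leq16\int_D|w|.
\end{equation}
To see this, choose $\zeta'\in D$ at which $|w|$ is at most its mean over $D$, and apply the sub-mean value inequality on $D(\zeta',4r)\supset3D$.

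The next lemma is a standard form of Cartan's estimate.

\begin{lemma}\label{lem:cartan}
Let $O\subset\C$ be open and connected, $K\subset O$ compact, and $t_*\in O$. There are $C,c>0$ with the following property. If $M\geq1$ and $f$ is holomorphic on $O$, with $|f|\leq e^M$ and $|f(t_*)|\geq e^{-M}$, then
\[
\operatorname{area}\{t\in K:|f(t)|\leq e^{-\lambda}\}\leq Ce^{-c\lambda/M}\qquad\text{for all }\lambda>0.
\]
\end{lemma}

\begin{proof}
The function $w=M^{-1}\log|f|-1$ is subharmonic, with $w\leq0$ and $w(t_*)\geq-2$. The sub-mean value inequality at $t_*$, followed by \eqref{eq:chain} along chains of discs, bounds $w$ in $L^1_{\rm loc}(O)$ independently of $f$ and $M$. Fix an open set $O'$ with $K\subset O'\Subset O$. The measure $\mathfrak m=(2\pi)^{-1}\Delta w$ then has mass at most a fixed $m_*$ on $O'$, and
\[
w(t)=\int_{O'}\log|t-\zeta|\,d\mathfrak m(\zeta)+h(t).
\]
Here $h$ is harmonic on $O'$ and uniformly bounded in $L^1(O')$, hence uniformly bounded on $K$. By Jensen's inequality and the local integrability of $|t|^{-1}$, we have $\int_Ke^{-w/m_*}\leq C$. Chebyshev's inequality finishes the proof.
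\end{proof}

\section{The growth estimate}

The following bound was used in Step 4 above. Its proof is the usual determinant argument of resonance theory (compare \cite[Chapters 3 and 4]{DZ}).

\begin{proposition}\label{prop:growth}
Let $P\in\cM$ and $\mu\in\cH^*$, and suppose that $\mu_k=\mu\circ T(k)^{-1}$ is holomorphic on $\Pi$. There are $C$ and $N$ such that $\log\|\mu_k\|\leq C|k|^N$ for $|\re k|\geq10$.
\end{proposition}

\begin{proof}
Write $T(i)^{-1}T(k)=I-K(k)$, where $K(k)=T(i)^{-1}(R_0(i)-R_0(k))Q$. The singular values of the inclusion $H^4(B)\to H^2(B)$ are $O(j^{-2/n})$, so this inclusion is in the Schatten class $\mathfrak S_n$. By \eqref{eq:smoothing}, $K$ is a holomorphic $\mathfrak S_n$ valued function on $\Pi$.

Let $|\re k|\geq1$. We claim that $K=K_1+K_2$, where the $\mathfrak S_n$ norm of $K_1$ is polynomially bounded in $k$, and $K_2$ has rank at most $C|k|^n$ and norm at most $e^{C|k|}$. For $\im k\geq0$, take $K_2=0$ and use (R1), \eqref{eq:smoothing} and interior elliptic regularity. For $\im k<0$, compare $K(k)$ with $K(-k)$ by (R2). Replace the exponential in (R2) by its Taylor polynomial of degree $\lceil C|k|\rceil$, with $C$ large. The remainder kernel is uniformly bounded on $B\times B$, together with four derivatives. The polynomial part gives $K_2$.

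It follows that $K^n$ differs from $K_1^n$ by an operator of rank at most $C|k|^n$, and that the trace norm of $K_1^n$ is polynomially bounded. So, for some $N_1\geq1$, the singular values of $K^n$ satisfy
\[
\prod_j\big(1+s_j(K^n)\big)\leq\big(1+\|K\|^n\big)^{C|k|^n}\exp\|K_1^n\|_{\mathfrak S_1}\leq\exp(C|k|^{N_1}).
\]
Let $F(k)=\det(I-K(k)^n)$. This function is holomorphic on $\Pi$, and $F(i)=1$. Both $|F|$ and $|F|\,\|(I-K^n)^{-1}\|$ are bounded by the product above \cite[Chapters IV and V]{GK}. Since $(I-K)^{-1}=(I+K+\dots+K^{n-1})(I-K^n)^{-1}$, we get
\begin{equation}\label{eq:muF}
\log|F(k)|\leq C|k|^{N_1},\qquad \log\|\mu_k\|\leq C|k|^{N_1}-\log|F(k)|.
\end{equation}

We treat $\re k\geq10$; the other half plane is identical. For a large constant $C$, the function $w(\zeta)=\log|F(\zeta)|-C|k|^{N_1}$ is subharmonic and nonpositive on $\{\re\zeta>1,\ |\zeta|<10|k|\}$. Put $D_\zeta=D(\zeta,\re\zeta/10)$. The integral of $|w|$ over the fixed disc $D_{10}$ is at most $C|k|^{N_1}$.

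Join $10$ to $k$ by the polygonal path through $|k|$ and $|k|+i\im k$. Along this path there is a chain of $O(\log|k|)$ discs $D_\zeta$, from $D_{10}$ to $D_k$, each contained in the triple of its predecessor. Repeated use of \eqref{eq:chain} gives $\int_{D_k}|w|\leq C|k|^N$ for some $N\geq N_1$. Since $\log\|\mu_\zeta\|$ is subharmonic, averaging \eqref{eq:muF} over $D_k$ proves the proposition.
\end{proof}

\end{document}
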